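\documentclass[letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\umd}[1][d]{\mathscr{G}_{n,#1}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title{Hamiltonian Decompositions of Random Regular Graphs and Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $d=d(n)$ with $3\le d\le n-1$, the edges of a random $d$-regular graph on $n$ vertices can a.a.s.\ be partitioned into Hamiltonian cycles and at most one perfect matching. This was known for fixed $d$ and for $d$ linear in $n$. For small degrees, we use a quantitative form of small subgraph conditioning to remove Hamiltonian cycles one at a time with summable errors. For the other degrees, we prove a deterministic theorem: every $d$-regular graph or digraph with two-sided spectral gap $\gamma d$ and $d\ge(\log n/\gamma)^C$ has such a decomposition. This extends the theorem of K\"uhn and Osthus on regular expanders from linear to polylogarithmic degree.
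\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\umd$ be the uniform distribution on simple $d$-regular graphs with $n$ labeled vertices, where $nd$ is even. Robinson and Wormald~\cite{RW94} proved by \emph{small subgraph conditioning} that such a graph is a.a.s.\ Hamiltonian when $d\ge3$ is fixed. Cooper, Frieze and Reed~\cite{CFR02} and Krivelevich, Sudakov, Vu and Wormald~\cite{KSVW01} extended this to all degrees.

One can ask for much more than a single cycle. A \emph{Hamiltonian decomposition} of a $d$-regular graph is a partition of its edges into $\lfloor d/2\rfloor$ Hamiltonian cycles and, if $d$ is odd, one perfect matching. For fixed $d\ge 3$, a random regular graph a.a.s.\ has one. This is the theorem of Kim and Wormald~\cite{KW01}, with the odd case going back to~\cite{RW94}. For $d\ge\epsilon n$, it follows from the work of K\"uhn and Osthus on dense expanders~\cite{KO13,KO14}.

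The degrees in between have remained open. There one knows that almost all edges can be packed into Hamiltonian cycles~\cite{DKL25}, and that for even $n$ there is a decomposition into perfect matchings~\cite{FJ20}. Optimal packings in the binomial random graph, as in~\cite{KKO15}, make use of the spare edges created by unequal degrees, and a regular graph has none. See~\cite{Fri19} for a survey of these problems. Our first theorem covers every degree.

\begin{theorem}\label{thm:random}
For any $d=d(n)$ with $3\le d\le n-1$ and $nd$ even,
\[
\Pr_{\umd}[\text{$G$ has a Hamiltonian decomposition}]\to1 .
\]
\end{theorem}

\subsection{Expanders}

For most degrees, the only property of the random graph that we use is its spectral gap. Our digraphs have no loops or repeated arcs, though opposite arcs are allowed. A digraph is $d$-regular if all in- and out-degrees equal $d$. For a $d$-regular graph or digraph $G$ with adjacency matrix $M$, put
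\[
\lambda(G):=\norm{M-\tfrac dnJ},
\]
where $J$ is the all-ones matrix. This is the second singular value of $M$. For a graph, it is the largest absolute value of a nontrivial eigenvalue.

\begin{theorem}\label{thm:graph}
There is an absolute constant $C$ with the following property. Let $n\ge3$ and $0<\gamma\le1$. Every $d$-regular graph $G$ on $n$ vertices with
\[
\lambda(G)\le(1-\gamma)d\qquad\text{and}\qquad d\ge(\log n/\gamma)^C
\]
has a Hamiltonian decomposition.
\end{theorem}

\begin{theorem}\label{thm:digraph}
The arcs of any $d$-regular digraph satisfying the same hypotheses can be partitioned into $d$ directed Hamiltonian cycles.
\end{theorem}

K\"uhn and Osthus~\cite{KO13} decomposed regular robust outexpanders of linear degree, and they deduced Kelly's conjecture for large regular tournaments. The nontrivial eigenvalues of a regular tournament come in conjugate pairs, and its adjacency matrix is normal. Hence $2\lambda^2\le nd-d^2=d(d+1)$, and Theorem~\ref{thm:digraph} gives a new proof of this consequence.

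For sparse expanders, even the existence of one Hamiltonian cycle is recent. It was proved for $d/\lambda$ at least a large constant in~\cite{DMM24}, for weak expanders of polylogarithmic degree by Brada\v c and Janzer~\cite{BJ26}, and for fixed $\gamma$ and large $d$ by M\"uyesser~\cite{Muy26}. The closest packing result is that of Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKL25}, who find $(\frac12-\epsilon)d$ edge-disjoint Hamiltonian cycles when $d/\lambda\ge C(\epsilon)$. We do not know whether Theorem~\ref{thm:graph} holds for large constant $d$, and we have not tried to optimize $C$.

\subsection{Quantitative estimate}

For small degrees we follow Johnson and Paquette~\cite{JP13}. Let $H_n$ be the number of Hamiltonian cycles. Then $H_n/\E H_n$ is the Radon--Nikodym derivative of the model with a planted Hamiltonian cycle. Their idea is to estimate this derivative uniformly in $d$ and $n$, so that the two models can be compared while the degree grows. In the pairing model, they show that its second moment is close to
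\begin{equation}\label{eq:series}
\frac d{d-2}=\exp\Bigl(\sum_{k\text{ odd}}\frac{2}{k(d-1)^k}\Bigr),
\end{equation}
where the $k$th term is accounted for by the cycles of length $k$.

We would like to make this comparison at degrees $d,d-2,d-4,\ldots$ in turn. The total variation bound that comes from \eqref{eq:series} has order $d^{-1/2}$, which is not summable. However, the term $k=1$ is due to loops. After conditioning on simplicity, the series should start with the triangles, and we prove that it does.

\begin{proposition}\label{prop:variance}
There is a constant $d_*$ such that for $d_*\le d\le n^{1/100}$,
\[
\Var_{\umd}\Bigl[\frac{H_n}{\E_{\umd}H_n}\Bigr]=O(d^{-3}).
\]
\end{proposition}

\begin{theorem}\label{thm:coupling}
For $5\le d\le n^{1/100}$, there is a coupling of $G\sim\umd$ and $G'\sim\umd[d-2]$ such that, with probability $1-O(d^{-3/2})$, the graph $G$ is the edge-disjoint union of $G'$ and a Hamiltonian cycle.
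\end{theorem}

The results of~\cite{JP13} for simple graphs require $d=o(\sqrt{\log n})$, so we compute directly in $\umd$. Gao~\cite{Gao23} proved the analogous variance bound for perfect matchings, and she summed the resulting errors in the same way to nest random regular graphs.

\subsection{Absorption}

We now sketch the proof of Theorem~\ref{thm:digraph}. As in~\cite{KO13}, we set aside an absorbing subgraph, decompose nearly all of the rest, and absorb what is left.

Our absorber is made of \emph{switching systems}. Given two small sets $S$ and $T$, a switching system is a union of three spanning families of paths from $S$ to $T$. Its arcs can be redistributed among the three families so that any three perfect matchings from $T$ to $S$ close them into Hamiltonian cycles. No arc is lost in the redistribution. It is therefore enough to divide the leftover arcs, together with some reserved ones, into regular bipartite graphs between prescribed small sets. This can be done with network flows.

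The idea of rerouting paths through a network of switches is taken from sorting networks, which were embedded in expanders by Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMM23}. Our switch is built on a subdivision of the $K_{2,3}$ exchange used in~\cite{KO13}.

\subsection{Organization}

Section~\ref{sec:supporting} contains lemmas on sampling, factors and paths in expanders. We construct switching systems in Section~\ref{sec:switch}. In Section~\ref{sec:absorb} we use them to obtain the approximate decomposition and the absorber. Section~\ref{sec:variance}, which can be read independently, proves Proposition~\ref{prop:variance}. The theorems are deduced in Section~\ref{sec:main}.

\subsection{Notation}

The constants implied by $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ do not depend on $n$, $d$ or $\gamma$. Logarithms are natural, $\norm{\cdot}$ is the Euclidean or operator norm, and $[a]_b=a(a-1)\cdots(a-b+1)$. A \emph{neighbor} in a digraph is an in- or out-neighbor. An event is \emph{very likely} if it fails with probability $n^{-\omega(1)}$. We take union bounds over polynomially many such events without comment.

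\section{Supporting tools}\label{sec:supporting}

In Sections~\ref{sec:supporting}--\ref{sec:absorb}, $n$ is sufficiently large, all digraphs have at most $n$ vertices, $0<\gamma\le\frac12$, and
\[
\Lambda:=\lceil\log n/\gamma\rceil .
\]
Note that $1/\Lambda=o(\gamma)$. For vertex sets $A$ and $B$ in a digraph, the \emph{pair} $(A,B)$ is the bipartite graph formed by the arcs from $A$ to $B$. A vertex of $A\cap B$ appears once on each side.

\begin{definition}
A pair $(A,B)$ with $A\times B$ adjacency matrix $M$ is \emph{good} with density $p\le 1$ if $p|A|,\,p|B|\ge\Lambda^{500}$ and the following hold:
\begin{enumerate}[(G1)]
\item every row sum is $(1+O(\Lambda^{-2}))p|B|$, and every column sum is $(1+O(\Lambda^{-2}))p|A|$;
\item $\norm{M-pJ}\le(1-\gamma+O(\Lambda^{-1}))\,p\sqrt{|A||B|}$.
\end{enumerate}
A digraph on $V$ is good if $(V,V)$ is good.
\end{definition}

In each lemma below, the implied constants in the conclusion depend only on those in the hypotheses. Every pair that we use is obtained from the original digraph by a bounded number of operations, so all constants remain absolute.

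\begin{lemma}\label{lem:delete}
A good pair still satisfies \textup{(G1)} and \textup{(G2)} after deleting
\begin{enumerate}[i)]
\item an $O(\Lambda^{-2})$ proportion of the arcs at each vertex, or
\item an $O(\Lambda^{-2})$ proportion of the vertices on one side, provided that every vertex on the other side loses an $O(\Lambda^{-2})$ proportion of its arcs.
\end{enumerate}
Condition \textup{(G2)} also survives adding or deleting an $O(\Lambda^{-1})$ proportion of the arcs at each vertex, and multiplying $p$ by $1+O(\Lambda^{-1})$.
\end{lemma}

\begin{proof}
Passing to a submatrix does not increase the norm. The norm of a nonnegative matrix is at most the geometric mean of its largest row sum and its largest column sum.
\end{proof}

We use two matrix inequalities from~\cite{Tro12}. Let $X_i$ be independent random matrices with at most $n$ rows and columns. If they are positive semidefinite, $\norm{X_i}\le R$, and $\norm{\E\sum X_i}\le\mu$, then
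\begin{equation}\label{eq:chernoff}
\Pr\Bigl[\norm{\textstyle\sum X_i}\ge(1+\delta)\mu\Bigr]\le n\exp\bigl(-\delta^2\mu/(3R)\bigr)\qquad(0<\delta\le1).
\end{equation}
If they have mean zero and norm at most $1$, and both $\norm{\E\sum X_iX_i^T}$ and $\norm{\E\sum X_i^TX_i}$ are at most $\sigma^2$, then
\begin{equation}\label{eq:bernstein}
\Pr\Bigl[\norm{\textstyle\sum X_i}\ge t\Bigr]\le2n\exp\bigl(-t^2/(2\sigma^2+t)\bigr).
\end{equation}

\begin{lemma}\label{lem:sample}
Each of the following pairs is very likely to be good, provided that its density times the size of either side is at least $\Lambda^{500}$.
\begin{enumerate}[i)]
\item The pair $(A,B')$, where $(A,B)$ is good and $B'\subseteq B$ is a uniform subset of a given size. The same holds with the sides exchanged.
\item The pair $(\pi A,\pi B)$ in a good digraph on $V$, where $\pi$ is a uniform permutation of $V$ and $A,B\subseteq V$ are any sets of size $O(\Lambda^{-2}|V|)$.
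\item The pair obtained from a good pair with equal sides by keeping each arc independently with probability $q$.
\end{enumerate}
The density is unchanged in the first two cases and multiplied by $q$ in the third.
\end{lemma}

\begin{proof}
Condition (G1) follows from Chernoff's inequality in all cases. In the third case, (G2) follows from \eqref{eq:bernstein} with $\sigma^2=2qp|A|$ and $t=qp|A|/\Lambda$.

For the first case, let $x_b$ be the columns of $N=M-pJ$, so that $\norm{x_b}^2\le3p|A|$. Select each column independently with probability $|B'|/|B|$, and apply \eqref{eq:chernoff} to the sum of the selected matrices $x_bx_b^T$. We take $\delta=1/\Lambda$ and $\mu=(1-\gamma+O(\Lambda^{-1}))^2p^2|A||B'|$. The failure probability is at most $n\exp(-\Omega(p|B'|/\Lambda^2))$. Conditioning on selecting exactly $|B'|$ columns multiplies this by at most $n+1$.

For the second case, suppose first that $A$ and $B$ are disjoint. Choose $\pi A$, delete it from the other side, and choose $\pi B$ from what remains. The first case and Lemma~\ref{lem:delete} give the result. This argument also works if the sides are smaller by a constant factor.

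In general, let $Q$ be a uniform subset of $V$, and put $\theta=(1-\gamma+O(\Lambda^{-1}))p\sqrt{|A||B|}$. By the disjoint case and Markov's inequality, $\pi$ is very likely to have the following property: for all but an $n^{-2}$ proportion of the sets $Q$, the restriction of $N$ to $(\pi A\cap Q)\times(\pi B\setminus Q)$ has norm at most $\theta/2$. For unit vectors $x,y$ supported on $\pi A,\pi B$, we then have
\[
x^TNy\le4\,\E_Q\bigl[x_Q^TNy_{Q^c}\bigr]+1\le2\theta\,\E_Q\bigl[\norm{x_Q}\norm{y_{Q^c}}\bigr]+2\le\theta+2 .
\]
The first error term accounts for the diagonal of $N$, and the last step is the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $(A,B)$ be good with $|A|=|B|$, and put $\Delta=p|A|$. Let $b$ assign nonnegative integers to its vertices, with equal sums on the two sides. There is a subgraph with degrees $b$ if, for some $0<\rho<1$ and all $v$,
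\begin{equation}\label{eq:factor}
|b(v)-\rho\deg(v)|\le\min(\rho,1-\rho)\,\gamma\Delta/3 .
\end{equation}
In particular, there is one if $b(v)=(1+O(\Lambda^{-2}))t$ for all $v$, where $1\le t\le(1-\frac1{2\Lambda})\Delta$.
\end{lemma}

\begin{proof}
Let $X\subseteq A$ and $Y\subseteq B$ have densities $\alpha$ and $\beta$. Put
\[
w=|X|+|Y|,\qquad e_1=e(X,B\setminus Y),\qquad e_2=e(A\setminus X,Y).
\]
Suppose that $\theta=(\alpha+\beta)/2\le\frac12$. Split the indicators of $X$ and $Y$ into constant and mean-zero parts. Then (G1) and (G2) give
\begin{align*}
e(X,Y)&\le\Delta|A|\Bigl(\alpha\beta+(1-\gamma)\sqrt{\alpha(1-\alpha)\beta(1-\beta)}\Bigr)+O(\Delta w/\Lambda)\\
&\le\Delta|A|\bigl(\theta^2+(1-\gamma)\theta(1-\theta)\bigr)+O(\Delta w/\Lambda)
\le\tfrac12\Delta w\bigl(1-\tfrac\gamma2+O(\Lambda^{-1})\bigr).
\end{align*}
Subtract twice this from the degree sum of $X\cup Y$. Passing to complements when $\theta>\frac12$, we find in all cases that
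\begin{equation}\label{eq:cut}
e_1+e_2\ge\tfrac13\gamma\Delta\min(w,2|A|-w).
\end{equation}

The function $b-\rho\deg$ has equal sums on the two sides. Hence its sum over $X$ minus its sum over $Y$ only changes sign when both sets are complemented. By \eqref{eq:factor} and \eqref{eq:cut},
\[
b(X)-b(Y)\le\rho(e_1-e_2)+\min(\rho,1-\rho)(e_1+e_2)\le e_1 .
\]
This is the max-flow min-cut condition for the required subgraph. For the last assertion, take $\rho=t/\Delta$ and use $1/\Lambda=o(\gamma)$.
\end{proof}

An oriented path is \emph{alternating} if its arcs point alternately forward and backward. The next lemma finds disjoint paths by random walks and the local lemma, a method of Broder, Frieze and Upfal~\cite{BFU99}.

\begin{lemma}\label{lem:link}
Let $(W,W)$ be good with density $p$, put $\Delta=p|W|$, and let $R$ be a vertex set disjoint from $W$. Suppose that each vertex of $R$ has at least $\Delta/2$ in-neighbors and at least $\Delta/2$ out-neighbors in $W$, and that each vertex of $W$ has $O(\Lambda^{-3}\Delta)$ neighbors in $R$.

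Consider a list of requests. Each asks for a directed or alternating path, with a specified orientation and a specified length in $[10\Lambda,11\Lambda]$, between two specified vertices of $R$. If each vertex occurs in $O(1)$ requests, then all requests can be met by paths whose interiors are disjoint subsets of $W$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:factor}, there is a regular subdigraph on $W$ of degree $\lfloor(1-1/\Lambda)\Delta\rfloor$. Its transition matrix $P$ is doubly stochastic, and $\norm{P-J/|W|}\le1-\gamma/2$ by Lemma~\ref{lem:delete}. Thus any product of at least $3\Lambda$ factors from $\{P,P^T\}$ has all entries between $1/(2|W|)$ and $2/|W|$. Any nonempty product has entries $O(1/\Delta)$.

Consider a request of length $L+2$. Let $\mu$ and $\nu$ be the uniform distributions on the appropriate neighborhoods of its ends in $W$. Let $P_1,\dots,P_L\in\{P,P^T\}$ correspond to its other arcs. Choose $X_0\sim\mu$ and $X_L\sim\nu$ independently, and join them by the Markov chain with these transition matrices, conditioned on its endpoints. Then
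\[
\Pr[X_0=x_0,\dots,X_L=x_L]\le2|W|\,\mu(x_0)\nu(x_L)\prod_{i=1}^LP_i(x_{i-1},x_i).
\]
Write $\mu_i=\mu P_1\cdots P_i$ and $\nu_i=P_{i+1}\cdots P_L\nu$. These are probability vectors with entries $O(1/\Delta)$.

For $i<j$, one of $i$, $j-i$ and $L-j$ is at least $3\Lambda$. Bounding the entries of the corresponding product by $2/|W|$ gives
\[
\Pr[X_i=X_j]=O(1/\Delta),\qquad\text{and likewise}\qquad\Pr[X_i=w]\le4\mu_i(w)+4\nu_i(w).
\]
So the walk is a path with probability at least $\frac12$. Condition on this, and make these choices independently for all requests.

The sum of the vectors $\mu$ and $\nu$ over all requests has entries $O(\Lambda^{-3})$. Doubly stochastic matrices preserve this bound, and only $O(1)$ different products of each length occur. Hence the expected number of paths through any vertex of $W$ is $O(\Lambda^{-2})$. It follows that each path meets $O(\Lambda^{-1})$ others in $W$ in expectation.

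For two requests, the event that their paths meet in $W$ is independent of all the events involving neither request. The remaining events have probabilities summing to $O(\Lambda^{-1})<\frac14$. By the Lov\'asz local lemma, with positive probability none of the events occurs.
\end{proof}

\section{Switching systems}\label{sec:switch}

Let $S$ and $T$ be disjoint sets of equal size in a digraph on $V$. An \emph{$(S,T)$-cover} is a family of disjoint directed paths that covers $V$, has $S$ as its set of initial vertices, and has $T$ as its set of terminal vertices. Given a cover $P$ and a bijection $\beta\colon T\to S$, we write $P+\beta$ for the result of adding the arcs $t\to\beta(t)$. These arcs need not belong to the digraph.

\begin{definition}
An \emph{$(S,T)$-switching system} is a subdigraph $Q$ with the following property. For any bijections $\beta_1,\beta_2,\beta_3\colon T\to S$, the arcs of $Q$ can be partitioned into $(S,T)$-covers $P_1,P_2,P_3$ such that each $P_k+\beta_k$ is a Hamiltonian cycle.
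\end{definition}

\begin{proposition}\label{prop:switch}
Let $D$ be a good digraph on $V$ with density $p$. Let $S$ and $T$ be disjoint sets of size $s\le\Lambda^{-9}|V|$, where $ps\ge\Lambda^{500}$. If every vertex has $O(ps)$ neighbors in $S\cup T$, then $D$ contains an $(S,T)$-switching system.
\end{proposition}

We think of the three covers as colors, indexed modulo $3$.

\subsection{A single switch}

Join two vertices $x$ and $y$ by three internally disjoint alternating paths of lengths $2a_1,2a_2,2a_3$, with the arcs at $x$ and $y$ pointing away from them. We call this digraph a \emph{core}. In \emph{state $0$}, color the arcs of the $k$th path $k,k+1,k,k+1,\ldots$, starting from $x$. In \emph{state $1$}, exchange the two colors on every path.

Paths $k-1$ and $k$ together form an alternating cycle with $c=a_{k-1}+a_k$ sources and $c$ sinks. The arcs of color $k$ in the two states are the two perfect matchings of this cycle. We may therefore label its sources $u_i$ and its sinks $w_i$, for $i\in\mathbb Z/c\mathbb Z$, so that these arcs are
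\[
u_i\to w_i\quad\text{in state $0$},\qquad u_i\to w_{i+1}\quad\text{in state $1$}.
\]

A \emph{wire} is a directed path that has the same color in all states and whose interior vertices are new. Add a wire of color $k$ from $w_i$ to $u_{i+1}$ for each $i$, with the following exceptions.
\begin{enumerate}[i)]
\item If $c$ is odd, omit the wire for $i=0$. With all wires present, color $k$ would lead from $u_i$ to $u_{i+1}$ in state $0$ and to $u_{i+2}$ in state $1$. Both rules give one cycle. So in both states, color $k$ forms one path from $u_1$ to $w_0$, on the same vertices.
\item If $c$ is even, omit the wires for $i=0$ and $i=1$. In state $0$, color $k$ forms a path from $u_1$ to $w_1$ and a path from $u_2$ to $w_0$. In state $1$, it forms a path from $u_1$ to $w_0$ and a path from $u_2$ to $w_1$. The two paths together cover the same vertices in both states.
\end{enumerate}
The core with its wires of all three colors is a \emph{switch}. Its part in one color is a \emph{piece}. The initial and terminal vertices of the paths in a piece are its \emph{entrances} and \emph{exits}.

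A \emph{$k$-switch} is a switch with $a_{k-1}=a_k=5\Lambda$ and $a_{k+1}=5\Lambda+1$. For this choice, $c$ is even for color $k$ and odd for the other two colors. Changing its state exchanges the exits of two paths of color $k$. In each of the other colors, it changes only the order in which one path visits its vertices.

\subsection{Construction of the system}

\begin{proof}[Proof of Proposition~\ref{prop:switch}]
By Lemma~\ref{lem:delete}, the digraph induced on $V_0=V\setminus(S\cup T)$ is good. Choose disjoint random subsets of $V_0$ with sizes
\[
|A|=|B|=s,\qquad|W_0|=6(s-1),\qquad|W_1|=\Lambda^3s,\qquad|W_2|=\Lambda^6s .
\]
By Lemma~\ref{lem:sample}, we may assume that $(W_1,W_1)$, $(W_2,W_2)$, $(A,V_0)$ and $(V_0,B)$ are good. By Chernoff's inequality, we may also assume that for each of the five sets $U$, every vertex of $V$ has $(1+o(1))p|U|$ in-neighbors and $(1+o(1))p|U|$ out-neighbors in $U$.

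We first describe the structure to be embedded. Take $s-1$ switches of each of the three kinds. For each color, list its $3(s-1)$ pieces in some order, and join one exit of each piece to one entrance of the next by a wire. There were $4(s-1)$ entrances and $4(s-1)$ exits in this color, so $s$ of each remain free. Add three more sets of $s$ wires in this color: one matching $S$ to the free entrances, one matching the free exits to $A$, and one matching $B$ to $T$. Give all wires length $10\Lambda$. Then lengthen some of the wires leaving $S$ by one, so that the number of vertices of $V$ missed by each color will be divisible by $s$.

Place the vertices $x,y$ of the cores at distinct vertices of $W_0$. Lemma~\ref{lem:link}, with $W=W_1$ and $R=W_0$, embeds the cores. A second application, with $W=W_2$ and $R=S\cup T\cup A\cup B\cup W_0\cup W_1$, embeds all the wires.

We now complete the colors one at a time, using only arcs that are still unused. Let $V_k$ be the set of vertices missed by color $k$. It is obtained from $V_0$ by deleting part of the five chosen sets. By Lemma~\ref{lem:delete}, the pairs $(A,V_k)$, $(V_k,V_k)$ and $(V_k,B)$ are good. Partition $V_k$ at random into sets $L_1,\dots,L_h$ of size $s$. By Lemma~\ref{lem:sample}, we may assume that all consecutive pairs in the sequence $A,L_1,\dots,L_h,B$ are good. Each has a perfect matching by Lemma~\ref{lem:factor}, and we give these matchings color $k$.

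Let $Q$ consist of all the colored arcs. The wires between pieces go forward in the chosen order. Hence each color is an $(S,T)$-cover, whatever the states of the switches, and each of its paths meets a piece.

Now fix $\beta_1,\beta_2,\beta_3$. Each $P_k+\beta_k$ is a union of disjoint cycles. Examine the switches in turn. Change the state of a $k$-switch if its two paths of color $k$ lie on different cycles of $P_k+\beta_k$. This merges these two cycles, and it does not change the vertex set of any other cycle in any color. At the end, every piece lies within a single cycle of its color. Consecutive pieces are joined by wires, so they lie on the same cycle. Since every cycle meets a piece, each color has just one cycle.
\end{proof}

\begin{corollary}\label{cor:ham}
A good digraph on $V$ with $p|V|\ge\Lambda^{520}$ has a directed Hamiltonian cycle.
\end{corollary}

\begin{proof}
Choose disjoint random sets $S,T$ of size $\lfloor\Lambda^{-10}|V|\rfloor$. It is very likely that Proposition~\ref{prop:switch} applies and that $(T,S)$ is good. Take $\beta_1$ to be a perfect matching of this pair.
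\end{proof}

\section{Packing and absorption}\label{sec:absorb}

We will use K\"onig's theorem that a regular bipartite graph is a union of disjoint perfect matchings.

\subsection{Approximate decomposition}

The following argument shares the arcs among many random partitions into layers, as in the work of Frieze and Krivelevich~\cite{FK12}. The resulting paths are closed into cycles as in~\cite{FKL17}.

\begin{proposition}\label{prop:approx}
A good $d$-regular digraph on $n$ vertices with $d\ge\Lambda^{900}$ contains at least $(1-5\Lambda^{-61})d$ arc-disjoint Hamiltonian cycles.
\end{proposition}

\begin{proof}
Put $\eta=\Lambda^{-61}$, $m=\Lambda^{63}$ and $K=\Lambda^{190}$. Choose $K$ independent random partitions of the vertices into layers $V_1,\dots,V_m$ of size $\lfloor n/m\rfloor$ and a remainder $X$. In each partition, call the pairs $(V_i,V_{i+1})$ with $i<m$ \emph{inner}, and call $(V_m\cup X,V_1\cup X)$ \emph{closing}.

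By Lemma~\ref{lem:sample} and Chernoff's inequality, we may assume the following. All these pairs are good, with degrees $(1+O(\Lambda^{-200}))d/m$. Every arc lies in at most $(1+\eta)K/m$ inner pairs and at most $2K/m^2$ closing pairs.

Independently for each arc, assign it to at most one of the pairs containing it. Each inner pair receives it with probability $(1-3\eta)m/K$, and each closing pair with probability $\eta m^2/K$. This is possible because $(1-3\eta)(1+\eta)+2\eta\le1$. Restrict every pair to the arcs assigned to it. We may assume that all pairs are still good, that inner pairs have degrees $(1+O(\Lambda^{-200}))(1-3\eta)d/K$, and that closing pairs have degrees $(1+o(1))\Lambda^2d/K$.

Fix one partition, and let $t=\lceil(1-5\eta)d/K\rceil$. Condition \eqref{eq:factor} holds in each inner pair with $b\equiv t$ and $1-\rho=(2+o(1))\eta$. So each inner pair contains $t$ disjoint perfect matchings. These give $t$ arc-disjoint families of paths from $V_1$ to $V_m$. Add the vertices of $X$ to each family as paths of length zero, so that the family covers all vertices.

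Take the families in turn. Form a digraph whose vertices are the paths of the family, with an arc from one path to another if an unused arc of the closing pair joins the end of the first to the start of the second. Its adjacency matrix is that of the closing pair, with rows and columns permuted and at most $t$ arcs deleted from each row and column. It is good by Lemma~\ref{lem:delete}. Corollary~\ref{cor:ham} therefore joins the paths into a Hamiltonian cycle. In total we obtain $Kt\ge(1-5\eta)d$ cycles.
\end{proof}

\subsection{The absorber}

\begin{proposition}\label{prop:absorb}
Let $D$ be a good $d$-regular digraph on a set $V$ of $n$ vertices, with $d\ge\Lambda^{1000}$, and put $r=\lfloor\Lambda^{-60}d\rfloor$. There is a regular spanning subdigraph $F$ of degree $O(\Lambda^{-6}d)$ with the following property. For every $r$-regular digraph $L$ on $V$ that is arc-disjoint from $F$, the arcs of $F\cup L$ can be partitioned into Hamiltonian cycles.
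\end{proposition}

\begin{proof}
Put $m=\Lambda^{10}$. Choose independent random partitions $T_0,\dots,T_{m-1}$ and $S_0,\dots,S_{m-1}$ of $V$, with part sizes differing by at most one and $|T_c|=|S_c|$ for all $c$. We may assume that each $(T_c,S_c)$ is good, by Lemma~\ref{lem:sample} applied conditionally on $|T_c\cap S_c|$. We may also assume that the parts and the intersections $T_a\cap S_b$ have asymptotically their expected sizes, as do their intersections with every in- and out-neighborhood.

An arc from $T_a$ to $S_b$ has \emph{type} $(a,b)$. A set of arcs is \emph{balanced} if for every $c$ it has as many tails in $T_c$ as heads in $S_c$. Any regular spanning digraph is balanced.

\smallskip\noindent\emph{Classes.}
Let $t_1=3\Lambda^{22}r$ and $t_0=\Lambda^{22}t_1$. We use three kinds of classes $\kappa$, each with an index set $I_\kappa$ and a multiplicity $t_\kappa$:
\[
\begin{array}{llcc}
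\text{kind}&\text{one for each}&I_\kappa&t_\kappa\\ \hline
\text{first}&(a,b,\pm)\text{ with }0\le a,b<m&\{0,a,b\}&t_1\\
\text{second}&1\le a<m&\{0,a\}&t_1\\
\text{third}&0\le a<m&\{a\}&t_0
\end{array}
\]
Write
\[
T^\kappa=\bigcup_{c\in I_\kappa}T_c,\qquad S^\kappa=\bigcup_{c\in I_\kappa}S_c,\qquad W^\kappa=T^\kappa\cap S^\kappa .
\]
Also put $\tau=\sum_\kappa t_\kappa$ and $\tau_c=\sum_{\kappa\colon c\in I_\kappa}t_\kappa$. Then $\tau=O(\Lambda^{-6}d)$ and $\tau_c=(1+O(\Lambda^{-2}))t_0$.

\smallskip\noindent\emph{Construction of $F$.}
We reserve three disjoint sets of arcs.

First, for each class $\kappa=(a,b,\pm)$, reserve $r\lceil n/m\rceil$ arcs of type $(b,0)$ and the same number of type $(0,a)$. Choose them with tails outside $S^\kappa$ and with maximum degree $O(r)$. To find such arcs, keep each unused arc of the required type with probability $2rm/d$. All degrees are then very likely to be $(2+o(1))r$, and only an $O(1/m)$ proportion of the possible tails lie in $S^\kappa$. Let $Y$ be the set of all arcs reserved in this way. It has maximum degree $O(m^2r)=O(\Lambda^{-2}t_1)$. It is balanced, by the symmetry between $(a,b,\pm)$ and $(b,a,\pm)$.

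Second, for each $c$, take a random subgraph of $(T_c,S_c)$ avoiding $Y$, with each arc kept with probability $(1+1/\Lambda)t_0m/d$. We may assume that it is good and that, for every $\kappa$, each vertex has $O(t_0/m)$ neighbors in $W^\kappa$. Delete its arcs inside $T_c\cap S_c$. By Lemma~\ref{lem:factor}, it then has a subgraph $Z_c$ with degrees
\[
\tau_c-r-\deg_Y^+(v)\quad(v\in T_c),\qquad\tau_c-r-\deg_Y^-(v)\quad(v\in S_c).
\]
The two sums agree because $Y$ is balanced. These degrees are $(1+O(\Lambda^{-2}))t_0$, and we have discarded an $O(\Lambda^{-1})$ proportion of the arcs at each vertex. So $Z_c$ is good with density $t_0/|T_c|$. Let $Z=\bigcup_cZ_c$.

Third, for each class $\kappa$, reserve $t_\kappa/3$ switching systems from $S^\kappa\setminus W^\kappa$ to $T^\kappa\setminus W^\kappa$ in the digraph induced on $V\setminus W^\kappa$. These two sets have equal size $\Theta(n/m)$, and every vertex has $O(d/m)$ neighbors in $S^\kappa\cup T^\kappa$. At most $O(\tau)$ arcs at any vertex are ever reserved. Hence Lemma~\ref{lem:delete} and Proposition~\ref{prop:switch} supply the systems one after another.

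Let $F$ be the union of $Y$, $Z$ and the systems. A vertex of $T_c$ has out-degree $\tau_c-r$ in $Y\cup Z$ and out-degree $\tau-\tau_c$ in the systems. The same holds for in-degrees in $S_c$. Thus $F$ is $(\tau-r)$-regular.

\smallskip\noindent\emph{Distributing the arcs.}
Given $L$, we partition $L\cup Y\cup Z$ into sets $E_\kappa$ such that
\begin{equation}\label{eq:goal}
\text{$E_\kappa$ is a $t_\kappa$-regular subgraph of the pair $(T^\kappa,S^\kappa)$, and has no directed cycle.}
\end{equation}

Fix a linear order on $V$. Give the increasing arcs of $L$ of type $(a,b)$ to class $(a,b,+)$, and the decreasing ones to class $(a,b,-)$. Suppose a class receives $x$ arcs, so that $x\le r\lceil n/m\rceil$. Give it also $x$ arcs from each of its two reserved sets in $Y$. Its arcs are now balanced.

The unassigned part of $Y$ is balanced, and each of its arcs has a type containing $0$. So for each $a\ne0$, it has equally many arcs of types $(a,0)$ and $(0,a)$. Give these to the class of the second kind indexed by $a$.

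Every class of the first two kinds now holds a balanced set of arcs with maximum degree $O(\Lambda^{-2}t_1)$. Treat these classes in turn. For each $c\in I_\kappa$, add unassigned arcs of $Z_c$ that are not inside $W^\kappa$, so as to raise all out-degrees in $T_c$ and all in-degrees in $S_c$ to $t_1$. The unavailable arcs of $Z_c$ have maximum degree $O(m^2t_1+t_0/m)=O(\Lambda^{-2}t_0)$, so the available ones form a good pair. The required degrees are $(1+O(\Lambda^{-2}))t_1$, and their sums agree by balance. Lemma~\ref{lem:factor} therefore provides the arcs.

Every arc that remains has type $(c,c)$ for some $c$. Give it to the class of the third kind indexed by $c$. In $L\cup Y\cup Z$, all out-degrees in $T_c$ and all in-degrees in $S_c$ equal $\tau_c$. Each other class with $c\in I_\kappa$ has taken exactly $t_1$ of these, so this class is $t_0$-regular.

A directed cycle in $E_\kappa$ would lie inside $W^\kappa$. No arc of $E_\kappa\cap Z$ lies inside $W^\kappa$. An arc of $E_\kappa\cap Y$ was reserved for a class whose index set contains $I_\kappa$, so its tail is outside $S^\kappa$. The arcs of $E_\kappa\cap L$ are all increasing or all decreasing. This proves \eqref{eq:goal}.

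\smallskip\noindent\emph{Forming the cycles.}
Split $E_\kappa$ into $t_\kappa$ perfect matchings of $(T^\kappa,S^\kappa)$. By \eqref{eq:goal}, each matching is a family of disjoint directed paths from $T^\kappa\setminus W^\kappa$ to $S^\kappa\setminus W^\kappa$, whose set of interior vertices is $W^\kappa$. It thus defines a bijection between the first two sets. Give three matchings to each switching system of class $\kappa$. Each system, together with its three matchings, splits into three Hamiltonian cycles on $V$. These cycles use every arc of $F\cup L$.
\end{proof}

\section{Variance calculation}\label{sec:variance}

In this section $G\sim\umd$ and $d_*\le d\le n^{1/100}$, where $d_*$ is a large constant. We sum over the overlap of two cycles, as was done for fixed $d$ in~\cite{FJM96} and for the pairing model in~\cite{JP13}.

We need the following case of a theorem of McKay~\cite[Theorem~4.6]{McK85}. Let $X$ be a graph on our vertex set with maximum degree at most $4$, and let $g_v\in[d-4,d]$ be integers with even sum $\sigma$. The number of simple graphs that have degrees $g_v$ and are edge-disjoint from $X$ is
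\begin{equation}\label{eq:mckay}
\frac{(\sigma-1)!!}{\prod_vg_v!}\exp\bigl(-\xi-\xi^2-\mu+O(d^3/n)\bigr),\qquad
\xi=\frac{\sum_v[g_v]_2}{2\sigma},\quad\mu=\frac{\sum_{vw\in X}g_vg_w}{\sigma}.
\end{equation}
Let $\psi(X)$ be the value of $\xi+\xi^2+\mu$ for $g_v=d-\deg_X(v)$. Then
\begin{equation}\label{eq:subgraph}
\Pr[X\subseteq G]=\frac{(nd-2e(X)-1)!!}{(nd-1)!!}\prod_v[d]_{\deg_X(v)}\cdot\exp\bigl(\psi(\varnothing)-\psi(X)+O(d^3/n)\bigr).
\end{equation}
We have $\psi(\varnothing)=(d^2-1)/4$, and $\psi(C)=(d^2-5)/4$ for a Hamiltonian cycle $C$. In particular $\E H_n\ge2^n$.

Fix $C$. A proper subset $I$ of its edges has \emph{shape} $(k,j)$ if it consists of $k$ edges forming $j$ paths. The number of such sets is $s(0,0)=1$ for $k=0$, and otherwise
\[
s(k,j)=\frac{nj}{k(n-k)}\binom kj\binom{n-k}j .
\]
Each is contained in $2^{j-1}(n-k-1)!$ Hamiltonian cycles $C'$. If $C\cap C'=I$, then $C\cup C'$ has $k-j$ vertices of degree two, $2j$ of degree three, and $n-k-j$ of degree four. By \eqref{eq:subgraph},
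\begin{equation}\label{eq:second}
\frac{\E H_n^2}{(\E H_n)^2}=\frac1{\E H_n}+\bigl(1+O(d^3/n)\bigr)\sum_{k,j}b(k,j)\,c(k,j),
\end{equation}
where
\begin{align*}
b(k,j)&=s(k,j)\,\frac{2^j(n-k-1)!}{(n-1)!}\cdot\frac{(d-2)^{n-k+j}(d-3)^{n-k-j}}{(d(d-1))^n}\cdot\frac{(nd-1)!!\,(n(d-4)+2k-1)!!}{((n(d-2)-1)!!)^2},\\
c(k,j)&=\E\Bigl[\mathbf 1\{C\cap C'=I\}\exp\Bigl(\frac{d^2-9}4-\psi(C\cup C')\Bigr)\Bigr].
\end{align*}
In the last line, $I$ is uniform among the sets of shape $(k,j)$, and $C'$ is uniform among the Hamiltonian cycles containing $I$. The factor $c(k,j)$ is the correction for simplicity.

Call $(k,j)$ \emph{central} if $k/n$ and $j/n$ are within $n^{-2/5}$ of
\[
x_0=\frac2d\qquad\text{and}\qquad y_0=\frac{2(d-2)}{d(d-1)},
\]
respectively.

\subsection{The main term}

\begin{lemma}\label{lem:laplace}
The sum of $b(k,j)$ over central shapes is $d/(d-2)+O(d^4n^{-1/5})$. Its sum over the other shapes is at most $\exp(-\Omega(n^{1/5}))$.
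\end{lemma}

\begin{proof}
Write $x=k/n$, $y=j/n$, $w=x-y$ and $z=1-x-y$. Stirling's formula gives $b(k,j)\le n^{O(1)}e^{n\phi(x,y)}$, where
\begin{align*}
\phi(x,y)={}&x\log x+2(1-x)\log(1-x)-2y\log y-w\log w-z\log z+y\log2\\
&+(1-x+y)\log(d-2)+z\log(d-3)-\log(d(d-1))\\
&+\tfrac d2\log d+\tfrac12(d-4+2x)\log(d-4+2x)-(d-2)\log(d-2).
\end{align*}
For central shapes it gives the sharper estimate
\begin{equation}\label{eq:stirling}
b(k,j)=\frac{1+O(d^2/n)}{2\pi n(1-x)\sqrt{xwz}}\,e^{n\phi(x,y)} .
\end{equation}
The derivatives of $\phi$ are
\[
\phi_x=\log\frac{xz(d-4+2x)}{(1-x)^2w(d-2)(d-3)},\qquad\phi_y=\log\frac{2wz(d-2)}{y^2(d-3)} .
\]
At $(x_0,y_0)$ we have $w=w_0=2/[d]_2$ and $z=z_0=[d-2]_2/[d]_2$. Substitution shows that $\phi$, $\phi_x$ and $\phi_y$ all vanish there. With $\chi=1/x+2/(1-x)+2/(d-4+2x)$, the negative Hessian is
\[
\Sigma=\begin{pmatrix}\frac1w+\frac1z-\chi&\frac1z-\frac1w\\[2pt]\frac1z-\frac1w&\frac2y+\frac1w+\frac1z\end{pmatrix},
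\qquad\det\Sigma=\frac{2-\chi\,(2x(1-x)-y)}{ywz}.
\]

Consider the triangle $x/2\le y\le x\le\frac1{10}$, which contains all central shapes. In its interior, $2\chi x(1-x)\le\frac94$ and $\chi y\ge\frac12$. Hence $\det\Sigma\ge1/(4ywz)$. The lower right entry of $\Sigma$ is positive, and its trace is at most $6/w$. So its eigenvalues are at least $1/(24yz)\ge\frac13$, and
\[
\phi(x,y)\le-\tfrac16\bigl((x-x_0)^2+(y-y_0)^2\bigr)
\]
throughout the triangle. If $x\le\frac1{10}$ and $y<x/2$, then $\phi_y>0$, so $\phi(x,y)\le\phi(x,x/2)\le-\Omega(d^{-2})$. If $x>\frac1{10}$, then $\phi(x,y)=-x\log d+O(1)\le-1$, as $d_*$ is large. These bounds prove the second assertion.

On the central square, the second and third derivatives of $\phi$ are $O(d^2)$ and $O(d^4)$. In \eqref{eq:stirling} we can therefore freeze the prefactor at $(x_0,y_0)$, replace $\phi$ by its quadratic Taylor polynomial, and replace the sum by a Gaussian integral. The total relative error is $O(d^4n^{-1/5})$. At $(x_0,y_0)$,
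\[
\chi=\frac{d^3}{2(d-2)^2},\qquad2x_0(1-x_0)-y_0=\frac{2(d-2)^2}{d^2(d-1)},\qquad\det\Sigma=\frac1{x_0w_0z_0}.
\]
The integral thus contributes $\bigl((1-x_0)\sqrt{x_0w_0z_0\det\Sigma}\bigr)^{-1}=d/(d-2)$.
\end{proof}

\subsection{The correction for simplicity}

Put $u=1/(d-1)$. The next lemma cancels the first term of \eqref{eq:series}.

\begin{lemma}\label{lem:correction}
For central shapes, $c(k,j)\le\exp(-2u+O(u^3))$.
\end{lemma}

\begin{proof}
In the formulas below, we replace $(k/n,j/n)$ by $(x_0,y_0)$. The resulting errors are $O(d^2n^{-2/5})=O(u^3)$.

Suppose that $C\cap C'=I$. Let $i_v$ be the degree of $v$ in $I$, so that $g_v=d-4+i_v$ and $\sigma=n(d-4)+2k$. At $(x_0,y_0)$ we get $\sigma/n=(d-2)^2/d$ and $\xi=(d-3)^2/(2(d-1))$. Hence
\[
\xi+\xi^2=\frac{d^2-8d+23}4-6u+4u^2+O(u^3).
\]
Since $i_vi_w\ge1$ on the edges of $I$,
\begin{align*}
\sigma\mu&=(d-4)^2(2n-k)+(d-4)\sum_vi_v(4-i_v)+\sum_{vw\in C\cup C'}i_vi_w\\
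&\ge(d-4)^2(2n-k)+(d-4)(4k+2j)+k .
\end{align*}
It follows that
\[
\mu\ge\frac{(d-4)^2(2d-2)+(d-4)(12-4u)+2}{(d-2)^2}+O(u^3)=2d-10+12u-6u^2+O(u^3).
\]
Combining these,
\begin{equation}\label{eq:psi}
\frac{d^2-9}4-\psi(C\cup C')\le2-6u+2u^2+O(u^3).
\end{equation}

It remains to estimate the probability that $C'$ avoids the $N=n-k$ edges of $C\setminus I$. Fix $I$, and for such an edge $e=vw$ put $q_e=2^{1-i_v-i_w}$. These edges form an $N$-cycle when $I$ is contracted. A set of $h<N$ of them lies in $C'$ with probability at most $2^h/[N-1]_h$. If no two are consecutive on the $N$-cycle, the probability is exactly $\prod q_e/[N-1]_h$.

For $h=O(\log n)$, the $h$th inclusion--exclusion sum is therefore $(\nu^h+O(h^22^h/n))/h!$, where
\[
\nu=\frac1N\sum_eq_e=2-\frac{2j}N+\frac{\ell}{2N}
\]
and $\ell$ counts the edges of $C\setminus I$ with both ends on $I$. The Bonferroni inequalities give
\[
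\Pr[C\cap C'=I\mid I]=e^{-\nu}+O(1/n).
\]

Starting from a random path of $I$, the lengths of the gaps between paths form a uniform composition of $N$ into $j$ parts. The number of parts equal to one is $\ell$, so $\E\ell=j(j-1)/(N-1)$. We have $j/N=2u+O(u^3)$. Thus $\ell/(2N)$ has mean $2u^2+O(u^3)$. It is always $O(u)$, so its second moment is $O(u^3)$. Consequently
\[
\Pr[C\cap C'=I]=\exp\bigl(-2+4u-2u^2+O(u^3)\bigr).
\]
Together with \eqref{eq:psi}, this proves the lemma.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of Proposition~\ref{prop:variance}]
We always have $c(k,j)\le e^{d^2}$, since $\psi\ge0$. By Lemma~\ref{lem:laplace}, the noncentral shapes contribute $\exp(-\Omega(n^{1/5}))$ to \eqref{eq:second}. Also $d^4n^{-1/5}=O(u^3)$ and
\[
\frac d{d-2}=\frac{1+u}{1-u}=\exp\bigl(2u+O(u^3)\bigr).
\]
Lemmas~\ref{lem:laplace} and~\ref{lem:correction} now bound \eqref{eq:second} by $1+O(u^3)$.
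\end{proof}

\section{Main results}\label{sec:main}

In proving Theorems~\ref{thm:graph} and~\ref{thm:digraph}, we may halve $\gamma$ and increase $C$. We can thus assume that $\gamma\le\frac12$ and $d\ge\Lambda^{1001}$. We can also assume that $n$ is large, since otherwise the hypothesis would force $d\geq n$.

\begin{proof}[Proof of Theorem~\ref{thm:digraph}]
The digraph is good. We show that every good $d$-regular digraph $D$ on $n$ vertices with $d\ge\Lambda^{1000}$ has the required decomposition.

Take $F$ and $r$ from Proposition~\ref{prop:absorb}. The digraph $D\setminus F$ is regular, of degree $d'$ say, and it is good by Lemma~\ref{lem:delete}. Since $5\Lambda^{-61}d'\le r$, Proposition~\ref{prop:approx} gives $d'-r$ arc-disjoint Hamiltonian cycles in it. The remaining arcs of $D\setminus F$ form an $r$-regular digraph $L$, and $F\cup L$ splits into Hamiltonian cycles.
\end{proof}

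\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Orient the edges of $G$ independently at random. By Chernoff's inequality and \eqref{eq:bernstein}, the result is very likely to be good with density $d/(2n)$. Fix such an orientation $D_0$.

If $d$ is odd, then $n$ is even, and $D_0$ has a Hamiltonian cycle by Corollary~\ref{cor:ham}. Alternate edges of this cycle form a perfect matching. Removing them leaves $D_0$ good, so we may assume that $d$ is even.

By Lemma~\ref{lem:factor}, $D_0$ has a regular spanning subdigraph of degree $\lfloor(1-1/\Lambda)d/2\rfloor$. The other edges of $G$ form a regular graph of even degree $O(d/\Lambda)$. Reorient them along Euler tours of its components. This gives a $(d/2)$-regular orientation of $G$, which is good by the last part of Lemma~\ref{lem:delete}. The preceding proof decomposes it into Hamiltonian cycles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
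By adjusting the implied constant, we may assume $d\ge d_*$. Let $(G_0,C_0)$ be uniform among the edge-disjoint pairs consisting of a $(d-2)$-regular graph and a Hamiltonian cycle. The law of $G_0\cup C_0$ has Radon--Nikodym derivative $H_n/\E H_n$ with respect to $\umd$. By Proposition~\ref{prop:variance} and the Cauchy--Schwarz inequality, it is within total variation distance $O(d^{-3/2})$ of $\umd$.

The law of $G_0$ has derivative $\bar H_n/\E\bar H_n$ with respect to $\umd[d-2]$, where $\bar H_n$ counts Hamiltonian cycles in the complement. By \eqref{eq:mckay}, a graph drawn from $\umd[d-2]$ avoids a given $X$ of maximum degree at most $4$ with probability $\exp(-(d-2)e(X)/n+O(d^3/n))$. For independent uniform Hamiltonian cycles $C$ and $C'$, it follows that
\[
\frac{\E\bar H_n^2}{(\E\bar H_n)^2}=\bigl(1+O(d^3/n)\bigr)\,\E\,(1+\delta)^{|C\cap C'|},\qquad\delta=e^{(d-2)/n}-1 .
\]
Any $h<n$ edges of $C$ lie in $C'$ with probability at most $2^h/[n-1]_h$. The last expectation is therefore at most
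\[
\sum_{h<n}\frac n{n-h}\frac{(2\delta)^h}{h!}+\delta^n=1+O(d/n).
\]
So the law of $G_0$ is within distance $O(\sqrt{d^3/n})=O(d^{-3/2})$ of $\umd[d-2]$. Couple $G$ optimally with $G_0\cup C_0$, and $G'$ optimally with $G_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $\epsilon_n(d)$ be the probability that a graph drawn from $\umd$ has no Hamiltonian decomposition. By~\cite{KW01,RW94}, $\epsilon_n(d)\to0$ for every fixed $d\ge3$. Passing to subsequences, we are left with two cases.

Suppose that $d\to\infty$ and $d\le n^{1/100}$. Theorem~\ref{thm:coupling} gives $\epsilon_n(k)\le\epsilon_n(k-2)+O(k^{-3/2})$ for $5\le k\le d$ with $k\equiv d\pmod 2$. Fix $d_0\ge4$, and let $d_1\in\{d_0,d_0+1\}$ have the parity of $d$. Summing,
\[
\epsilon_n(d)\le\epsilon_n(d_1)+O(d_0^{-1/2}).
\]
Let $n\to\infty$ and then $d_0\to\infty$.

Suppose instead that $d>n^{1/100}$. Tikhomirov and Youssef~\cite{TY19} proved that for fixed $\alpha>0$ and $n^\alpha\le d\le n/2$, a graph drawn from $\umd$ a.a.s.\ has $\lambda(G)\le C_\alpha\sqrt d$. If $d>n/2$, then $\lambda(G)\le1+\lambda(\overline G)=O(\sqrt n)$ a.a.s. This follows from the same theorem applied to the complement $\overline G$, or from bounding $\lambda(\overline G)$ by its degree when that is below $n^{1/100}$. In either case $\lambda(G)\le d/2$ a.a.s., and Theorem~\ref{thm:graph} applies with $\gamma=\frac12$.
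\end{proof}

\begin{thebibliography}{KSVW01}

\bibitem[BFU99]{BFU99} A.~Z. Broder, A.~M. Frieze, and E.~Upfal. Static and dynamic path selection on expander graphs: a random walk approach. \emph{Random Structures Algorithms} 14, 1999.

\bibitem[BJ26]{BJ26} D.~Brada\v c and O.~Janzer. Hamiltonicity of regular sublinear expanders. arXiv:2605.15043, 2026.

\bibitem[CFR02]{CFR02} C.~Cooper, A.~Frieze, and B.~Reed. Random regular graphs of non-constant degree: connectivity and Hamiltonicity. \emph{Combin. Probab. Comput.} 11, 2002.

\bibitem[DKL+25]{DKL25} N.~Dragani\'c, J.~Kim, H.~Lee, D.~Munh\'a Correia, M.~Pavez-Sign\'e, and B.~Sudakov. Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions. Preprint, 2025.

\bibitem[DMM+24]{DMM24} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy, and B.~Sudakov. Hamiltonicity of expanders: optimal bounds and applications. arXiv:2402.06603, 2024.

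\bibitem[FJ20]{FJ20} A.~Ferber and V.~Jain. 1-factorizations of pseudorandom graphs. \emph{Random Structures Algorithms} 57, 2020.

\bibitem[FJM+96]{FJM96} A.~Frieze, M.~Jerrum, M.~Molloy, R.~Robinson, and N.~Wormald. Generating and counting Hamilton cycles in random regular graphs. \emph{J. Algorithms} 21, 1996.

\bibitem[FK12]{FK12} A.~Frieze and M.~Krivelevich. Packing Hamilton cycles in random and pseudo-random hypergraphs. \emph{Random Structures Algorithms} 41, 2012.

\bibitem[FKL17]{FKL17} A.~Ferber, G.~Kronenberg, and E.~Long. Packing, counting and covering Hamilton cycles in random directed graphs. \emph{Israel J. Math.} 220, 2017.

\bibitem[Fri19]{Fri19} A.~Frieze. Hamilton cycles in random graphs: a bibliography. arXiv:1901.07139, 2019.

\bibitem[Gao23]{Gao23} P.~Gao. The number of perfect matchings, and the nesting properties, of random regular graphs. \emph{Random Structures Algorithms} 62:935--955, 2023.

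\bibitem[HMMP23]{HMM23} J.~Hyde, N.~Morrison, A.~M\"uyesser, and M.~Pavez-Sign\'e. Spanning trees in pseudorandom graphs via sorting networks. arXiv:2311.03185, 2023.

\bibitem[JP13]{JP13} T.~Johnson and E.~Paquette. Quantitative small subgraph conditioning. arXiv preprint, 2013; revised 2015.

\bibitem[KKO15]{KKO15} F.~Knox, D.~K\"uhn, and D.~Osthus. Edge-disjoint Hamilton cycles in random graphs. \emph{Random Structures Algorithms} 46, 2015.

\bibitem[KO13]{KO13} D.~K\"uhn and D.~Osthus. Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments. \emph{Adv. Math.} 237:62--146, 2013.

\bibitem[KO14]{KO14} D.~K\"uhn and D.~Osthus. Hamilton decompositions of regular expanders: applications. \emph{J. Combin. Theory Ser. B} 104:1--27, 2014.

\bibitem[KSVW01]{KSVW01} M.~Krivelevich, B.~Sudakov, V.~H. Vu, and N.~C. Wormald. Random regular graphs of high degree. \emph{Random Structures Algorithms} 18, 2001.

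\bibitem[KW01]{KW01} J.~H. Kim and N.~C. Wormald. Random matchings which induce Hamilton cycles, and Hamiltonian decompositions of random regular graphs. \emph{J. Combin. Theory Ser. B} 81:20--44, 2001.

\bibitem[McK85]{McK85} B.~D. McKay. Asymptotics for symmetric 0-1 matrices with prescribed row sums. \emph{Ars Combin.} 19A:15--25, 1985.

\bibitem[M\"uy26]{Muy26} A.~M\"uyesser. Hamiltonicity of mildly pseudorandom regular graphs. arXiv:2609.35766, 2026.

\bibitem[RW94]{RW94} R.~W. Robinson and N.~C. Wormald. Almost all regular graphs are Hamiltonian. \emph{Random Structures Algorithms} 5:363--374, 1994.

\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12:389--434, 2012.

\bibitem[TY19]{TY19} K.~Tikhomirov and P.~Youssef. The spectral gap of dense random regular graphs. \emph{Ann. Probab.} 47:362--419, 2019.

\end{thebibliography}

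\end{document}
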